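\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\bv}{\mathbf v}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Infinitely many eigenvalues of periodic operators]{Infinitely many eigenvalues and large doubling constants for smooth periodic elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge3$ we construct a uniformly elliptic operator $-\nabla\cdot(A\nabla)$ on $\R^d$, with real, symmetric, smooth and periodic coefficients, that has infinitely many distinct eigenvalues. Thus the absolute continuity conjecture for periodic operators fails even if one asks for it only at high energy. The eigenfunctions decay doubly exponentially. As a consequence, in dimensions $d\ge4$, periodicity does not improve the exponential dependence of the doubling exponent on the Lipschitz constant. The proof combines whispering gallery modes, Gaussian wave packets with random frequencies, and an iteration that keeps track of Green's identity.
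\end{abstract}

\maketitle

\section{Introduction}

This paper studies the point spectrum of periodic elliptic operators and its effect on doubling inequalities in homogenization. The operators are
\begin{equation*}
\cL_\e=-\nabla\cdot\big(A(x/\e)\nabla\big),\qquad \e>0,
\end{equation*}
where the real symmetric $d\times d$ matrix $A$ has the following properties.
\begin{itemize}
\item Ellipticity: for some $\Lambda>0$,
\begin{equation}\label{ellip}
\Lambda|\xi|^2\le A(y)\xi\cdot\xi\le|\xi|^2,\qquad y,\xi\in\R^d.
\end{equation}
\item Periodicity and smoothness:
\begin{equation}\label{perio}
A\in C^\infty(\R^d),\qquad A(\cdot+n)=A\quad\text{for all }n\in\Z^d.
\end{equation}
\end{itemize}

A long-standing conjecture \cite[Conjecture 6.13]{K} asserts that the spectrum of $\cL_1$ on $L^2(\R^d)$ is absolutely continuous. By Floquet theory, this means that $\cL_1$ has no eigenvalues, or equivalently no flat bands. Thomas \cite{T} proved the corresponding statement for $-\Delta+V$. For variable leading coefficients it is known in dimension two (see \cite{SS}), under a reflection symmetry \cite{Fr}, and for metrics conformal to a product with a line \cite{KU}. Eigenvalues cannot occur near the bottom of the spectrum \cite{AKS1}. Recently Fu and Huang \cite{FH} excluded them for generic $A$, and recorded the general smooth case as open.

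In the opposite direction, Filonov \cite{Fi} found a compactly supported eigenfunction for coefficients that are H\"older continuous of every order below one. Unique continuation rules out this mechanism for Lipschitz coefficients. Krymskii, Logunov and Pagano \cite{KLP} constructed doubly exponentially decaying eigenfunctions on a cylinder, with $C^1$ coefficients that are not required to be periodic along the axis.

Kenig, Zhu and Zhuge \cite{KZZ} proposed to approach the conjecture through doubling inequalities. Armstrong, Kuusi and Smart \cite{AKS2} also pointed out that better doubling estimates would exclude eigenvalues high in the spectrum. Our main result disproves the conjecture, together with the weaker statement that the spectrum is absolutely continuous above some energy.

\begin{theorem}\label{thm.main}
Let $d\ge3$. There are a matrix $A$ satisfying \eqref{ellip} and \eqref{perio}, numbers $0<E_1<E_2<\cdots\to\infty$, and real functions $\mathsf u_k$ with $\|\mathsf u_k\|_{L^2(\R^d)}=1$, such that
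\begin{equation*}
-\nabla\cdot(A\nabla\mathsf u_k)=E_k\mathsf u_k\quad\text{in }\R^d.
\end{equation*}
Moreover, with $C,c>0$ independent of $k$,
\begin{equation}\label{decay}
|\mathsf u_k(x)|\le\exp\big(\sqrt{E_k}\,(C-ce^{c|x|})\big).
\end{equation}
\end{theorem}

The sequence $E_k$ that we obtain is very sparse. We first solve $-\nabla\cdot(A_0\nabla w_k)+Vw_k=\lambda_k\rho w_k$, with $A_0$ and $\rho$ fixed and a periodic potential $V$ as an unknown. A change of variables then removes $V$ and $\rho$. The construction has four steps.
\begin{itemize}
\item Step 1: We choose $A_0$ and an exponentially growing weight $\varphi$ for which H\"ormander's bracket is negative at some characteristic covector over each point. Gaussian packets at these covectors give approximate solutions of size $e^{-l_k\varphi}$, where $l_k\asymp\sqrt{\lambda_k}$.
\item Step 2: We cancel an error by dividing it by a packet and putting the quotient into $V$. Since $V$ is periodic, this disturbs every translate of every $w_k$. However, only a power of $\ln R$ of these functions have frequency at most $R$ at a given point. A random choice of the packets makes most of the disturbances nonresonant.
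\item Step 3: Some resonances cannot be avoided. They express the symmetry of the operator and the orthogonality of eigenfunctions with different eigenvalues. We remove them by controlling the fluxes in Green's identity along with the errors.
\item Step 4: Near the origin, $w_k$ is joined to a whispering gallery mode. All these modes belong to one resonator, and they are attached in disjoint shells.
\end{itemize}
The packets are those of H\"ormander \cite[Chapter VI]{H}; see also \cite{DSZ}. Step 1 is guided by the geometry of limiting Carleman weights \cite{DKSU}. Defining a potential by division is classical in counterexamples to unique continuation at infinity, such as Meshkov's \cite{Me}. The use of a gradient flow in Step 3 is suggested by Witten's deformation of the de Rham complex \cite{W}.

Our second result concerns the doubling constant. Lin and Shen \cite{LS} showed that, for suitable $\theta$, solutions of $\cL_\e(u_\e)=0$ in $B_1$ with
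\begin{equation}\label{precond}
\int_{B_1}u_\e^2\le N\int_{B_\theta}u_\e^2
\end{equation}
satisfy $\int_{B_r}u_\e^2\le C(N)\int_{B_{\theta r}}u_\e^2$ for all $r<1$, uniformly in $\e$. For $d\ge3$, the bound $C(N)\le\exp(\exp(CN^\tau))$, $\tau>0$, was proved in \cite{KZZ}, where the hope for $C(N)=N^{C(\ln\ln N)^p}$ was expressed. The bound was improved to $\exp(N^{C\ln\ln N})$ in \cite{AKS2}. If one ignores periodicity and uses only the Lipschitz constant, one gets the constant $N^{\exp(C/\e)}$; see \cite[Lemma 3.2]{KZZ}.

\begin{theorem}\label{thm.doubling}
Let $d\ge4$. There is a matrix $A$ satisfying \eqref{ellip} and \eqref{perio}, and a sequence of positive numbers $b_k\to\infty$, with the following property. For each $\theta\in(0,1/2]$ there is $c>0$ such that, for every $\e<c$ and every $k$, some nonzero solution of $\cL_\e(u_\e)=0$ in $\R^d$ satisfies \eqref{precond} with $N=e^{b_k/\e}$, and
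\begin{equation*}
\int_{B_r}u_\e^2\ge N^{\exp(c/\e)}\int_{B_{\theta r}}u_\e^2\qquad\text{for }r=\theta\text{ or }r=\theta^2.
\end{equation*}
\end{theorem}

Fixing $\e$ and letting $k\to\infty$, we see that the exponent $\exp(C/\e)$ is sharp even as $N\to\infty$. Fixing $k$ and letting $\e\to0$, we get $C(N)\ge\exp(N^c)$. So for $d\ge4$ the estimate hoped for in \cite{KZZ} is false, and that of \cite{AKS2} is sharp up to the factor $\ln\ln N$.

Section 2 constructs the medium and the weight, and Section 3 the packets. The linearized problem is solved in Section 4, and the resonator is attached in Section 5. Theorems \ref{thm.main} and \ref{thm.doubling} are proved in Sections 6 and 7. The letters $c,C$ denote positive constants independent of $k$ and of the sequence $(l_k)$.

\section{The medium and the weight}

Let $G(s)$ be a smooth, $1$-periodic, symmetric matrix function that vanishes for $|s|\le1/4$, and such that the matrices $G'(s)$ span all symmetric matrices. For small $\kappa>0$ put
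\begin{equation*}
A_0(x)=I+\kappa G(x_d),\qquad\cL=-\nabla\cdot(A_0\nabla).
\end{equation*}
We write $\nabla^2$ for the Hessian of the Riemannian metric $A_0^{-1}$. Let $\nu$ be a Euclidean unit vector and let $\psi(s,\nu)$ be smooth and $1$-periodic in $s$. By the formula for the Christoffel symbols, the Hessian of $\nu\cdot x+\kappa\psi(x_d,\nu)$ is the quadratic form $\kappa K+O(\kappa^2)$, where
\begin{equation*}
K(\xi)=\xi_d\,G'\nu\cdot\xi-\tfrac12\nu_d\,G'\xi\cdot\xi+\psi''\xi_d^2.
\end{equation*}
Set $\Theta(s,\nu,\xi)=K(\nu)+K(\xi)$. We extend $\Theta$ smoothly to $\nu$ near the unit sphere, keeping it even in $\xi$.

\begin{lemma}\label{lem.theta}
There are $\psi$ and $c_0>0$ such that, for all $s$ and $\nu$, the minimum of $\Theta(s,\nu,\cdot)$ over the unit sphere of $\nu^\perp$ is at most $-6c_0$.
\end{lemma}

\begin{proof}
The mean of $\Theta$ over this sphere is $m_0(s,\nu)+m_1(\nu)\psi''$, with $m_1>0$ and $\int_0^1m_0\,ds=0$. Choose $\psi_0$ so that the mean vanishes. Let $T(s,\nu)$ be the corresponding mean of $\Theta^2$.

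Take orthonormal $\xi^1,\xi^2\in\nu^\perp$ with $e_d\in\operatorname{span}(\nu,\xi^1)$. The polar form of $K$ at $(\xi^1,\xi^2)$ is $\frac12G'(s)(\xi^1_d\nu-\nu_d\xi^1)\cdot\xi^2$. Here $\xi^1_d\nu-\nu_d\xi^1$ is a unit vector, so this expression is nonzero for some $s$. Hence $\overline T(\nu)=\int_0^1T\,ds\ge c$.

Let $\psi_1''=T-\overline T$ and $\psi=\psi_0+t\psi_1$. Where $T\le\overline T/2$, the mean of $\Theta$ is now at most $-ct$. Elsewhere its minimum is at most $-c+Ct$. It remains to fix a small $t>0$.
\end{proof}

From now on, the inner product $\langle\cdot,\cdot\rangle$ and the length of covectors at $x$ are given by $A_0(x)$, and $\hat\nu=\nu/|\nu|$. Let $\Gamma=L\Z^d$, with $L$ a large integer.

\begin{lemma}\label{lem.weight}
There are $\kappa,\beta,r_0>0$ such that, for every large $L$, there is a smooth positive function $\varphi$ on $\{|x|\ge r_0/10\}$ with the following properties. Here $\hat\nu=\nabla\varphi/|\nabla\varphi|$, and the constants do not depend on $L$.
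\begin{itemize}
\item[(i)] $\varphi\asymp|\nabla\varphi|\asymp e^{\beta|x|}$ and $|\partial^\gamma\varphi|\le C_\gamma e^{\beta|x|}$. For $r=|x|\le r_0$, $\varphi$ is radial and $0<r\varphi'\le1/8$.
\item[(ii)] For every unit covector $\xi\perp\hat\nu$,
\begin{equation*}
\nabla^2\varphi(\hat\nu,\hat\nu)+\nabla^2\varphi(\xi,\xi)\le\kappa\big(\Theta(x_d,\hat\nu,\xi)+c_0\big)|\nabla\varphi|.
\end{equation*}
If $\dist(x,\Gamma)\le3r_0$, the left side is also at most $-c|\nabla\varphi|$.
\item[(iii)] $|\hat\nu(x+n)+\hat\nu(x+n')|\ge c$ for $|x|\le3r_0$ and $n,n'\in\Gamma\setminus\{0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S(x)=|x|+\kappa\chi(x)\psi(x_d,x/|x|)$, where $\chi=0$ on $B_1$ and $\chi=1$ outside $B_2$. Then $\nabla S=x/|x|+O(\kappa)$, and $\nabla^2S=\kappa K+O(\kappa^2)$ for $|x|\ge\bar r=\kappa^{-2}$.

Assume $L>10\bar r$. We modify $S$ twice in the unit ball around each $n\in\Gamma\setminus\{0\}$. Fix a finite $\kappa^2$-dense set of unit vectors that contains no antipodal pair. First add a cut-off linear function, of size $O(\kappa^2)$ in $C^2$, so that the direction of $\nabla S(n)$ belongs to this set. Then add $h(|x-n|)$, where $h$ is supported in $[0,1)$ and
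\begin{equation*}
-\kappa^2\le h'\le0,\qquad h''\le\kappa^2,\qquad h'(r)=-r\quad\text{for }r\le3r_0.
\end{equation*}
Such an $h$ exists if $r_0$ is small. These changes increase the Hessian by at most $O(\kappa^2)$. They make it at most $-1/2$ in $B_{3r_0}(n)$, and they give (iii) for small $r_0$.

Finally let $\beta=\kappa^2$ and $\varphi=F(S)$, where $F,F'>0$ and $F''\le\beta F'$. We require $F''=-CF'$ on $[0,\bar r+1]$, with $C$ large, and $F''=\beta F'$ on $[\bar r+2,\infty)$. Since $\nabla^2\varphi=F'\nabla^2S+F''\,dS\otimes dS$, we get (ii) for small $\kappa$. Multiplication of $F$ by a small constant gives (i).
\end{proof}

We may assume $r_0<1/20$, so that $\cL=-\Delta$ in $B_{4r_0}$. Let $\rho\ge1$ be smooth, $\Gamma$-periodic, radial in $B_{r_0/10}$ and equal to $1$ outside $B_{r_0/10}+\Gamma$. We take $m_\rho=\max_{B_{2r_0}}|x|^2\rho$ large.

Let $H_l$ be the zonal spherical harmonic of degree $l$ with maximum $1$. The first Dirichlet eigenfunction of $-\Delta U=\lambda\rho U$ in $B_{2r_0}$ with angular part $H_l$ is
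\begin{equation*}
U=r^{1-d/2}f(\ln r)H_l,\qquad f>0,\qquad f''=\big((l+d/2-1)^2-\lambda r^2\rho\big)f.
\end{equation*}
The variational principle gives $\lambda/l^2\to1/m_\rho$ as $l\to\infty$. For large $l$, comparison in the Riccati equation for $f'/f$ gives
\begin{equation}\label{riccati}
f'/f\ge-2l\quad(r\le r_0),\qquad f'/f\le-l/2\quad(r_0/10\le r\le r_0).
\end{equation}
The radial factor of $U$ is increasing on a fixed interval near $r=0$. Hence $\|U\|_{C^1(B_{r_0})}\le e^{(C_*-1)l}$, with $C_*=C_*(\rho)$, whenever the radial factor is at most $1$ at some point of $[r_0/4,r_0]$.

Fix a smooth function $\tilde\varphi$ on $\R^d$ that equals $\varphi$ outside $B_{r_0}$, equals $-C_*$ on $B_{r_0/2}$, and does not exceed $\varphi$. For $L$ large,
\begin{equation}\label{largeL}
|\nabla\tilde\varphi(x+n)|\ge2|\nabla\tilde\varphi(x)|\qquad\text{for }|x|\le3r_0,\ n\in\Gamma\setminus\{0\}.
\end{equation}

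The degrees $l_1<l_2<\cdots$ will be chosen in Section 5, with $l_1$ large and $l_{k+1}\ge2l_k$. Let $\lambda_k,U_k$ be the corresponding eigenvalues and modes. Put
\begin{equation*}
\varphi_k=l_k\varphi,\qquad\nu_k=\nabla\varphi_k,\qquad R_k(x)=l_ke^{\beta\sqrt{1+|x|^2}},\qquad P_k=e^{\varphi_k}(\cL-\lambda_k\rho)e^{-\varphi_k}.
\end{equation*}
We call $R_k(x)$ the \emph{level}. The principal symbol of $P_k$ and its zero set are
\begin{equation*}
p_k(x,\xi)=|\xi|^2-\tau_k^2+2i\langle\xi,\nu_k\rangle,\qquad\Sigma_k(x)=\{\xi\perp\nu_k:|\xi|=\tau_k\},
\end{equation*}
where $\tau_k^2=|\nu_k|^2+\lambda_k\rho$. The sphere $\Sigma_k(x)$ determines the covector $\bv_k=\tau_k\hat\nu_k$ up to sign. We say that $(x,\xi)$ is \emph{free} if $|\xi|\le CR_k$ and
\begin{equation*}
\{\re p_k,\im p_k\}=4\nabla^2\varphi_k(\xi,\xi)+4\nabla^2\varphi_k(\nu_k,\nu_k)+2\lambda_k\langle\nabla\rho,\nu_k\rangle\le-cR_k^3.
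\end{equation*}

By taking first $m_\rho$ and then $L$ large, we make $\lambda_k(\rho+|\nabla\rho|)/|\nu_k|^2$ as small as we like on $\{|x|\ge r_0/10\}$. We fix them so that Lemma \ref{lem.weight} gives the following. For $\xi$ within distance $cR_k$ of $\Sigma_k(x)$,
\begin{equation}\label{free}
(x,\xi)\text{ is free if }\dist(x,\Gamma)\le3r_0\text{ or }\Theta(x_d,\hat\nu_k,\hat\xi)\le-2c_0.
\end{equation}
By Lemma \ref{lem.theta}, the set
\begin{equation}\label{cap}
\{\xi\in\Sigma_k(x):\Theta(x_d,\hat\nu_k,\hat\xi)\le-4c_0\}
\end{equation}
occupies at least a fixed fraction of $\Sigma_k(x)$.

\section{Wave packets}

Fix $\sigma=1/(100d)$. At level $R$ we write $X\lesssim Y$ for $X\le C(\ln R)^CY$. A quantity is \emph{negligible} if it is $O(R^{-n})$ for every $n$, uniformly in all other parameters. All levels are at least $l_1$, and hence large.

\subsection{Local solvability}
An \emph{amplitude} of level $R$ centered at $y$ is a smooth function $\alpha$, supported in $|x-y|\le CR^{-1/2}\ln R$, with $|\partial^\gamma\alpha|\lesssim R^{|\gamma|/2}$ for every $\gamma$. An \emph{atom} of frequency $\xi\in\R^d$ is a function $\alpha e^{i\xi\cdot x}$. An \emph{atomic sum} is an integral of atoms against a complex measure, whose total variation we call the \emph{mass}.

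Fix a real even $\chi_0\in C_c^\infty(B_2)$ with $\chi_0=1$ on $B_1$. We measure functions by the local Wiener norm
\begin{equation*}
[f]_y=\big\|\mathcal F\big(\chi_0(R^{1/2}(\cdot-y))f\big)\big\|_{L^1},
\end{equation*}
where $R$ is the level at $y$. An inequality for $[f]$ is meant at every $y$. We have $|f(y)|\le C[f]_y$ and $[fg]_y\le C[f]_y\sup_x[g]_x$, the supremum being over $|x-y|\le CR^{-1/2}$. By Fourier inversion, a smooth cutoff of $f$ to $B(y,R^{-1/2})$ is an atomic sum of mass at most $C[f]_y$.

\begin{lemma}\label{lem.local}
Let $f$ be an atom with level $R$, center $y$ and frequency $\xi$. Assume one of the following.
\begin{itemize}
\item[(i)] The atom is \emph{elliptic}: $R_k(y)\lesssim R$ and $|p_k(y,\xi)|\ge R^{3/2+\sigma/2}$.
\item[(ii)] $R=R_k(y)$, the point $(y,\xi)$ is free, and $f$ is supported in $B(y,R^{-1/2})$.
\end{itemize}
Then there is $u$ such that $R^{3/2}u$ and $R^{1/2}\nabla u$ are atoms of frequency $\xi$, and $P_ku-f$ is a negligible multiple of an atom.
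\end{lemma}

\begin{proof}
The operator $e^{-i\xi\cdot x}P_ke^{i\xi\cdot x}-p_k(y,\xi)$ maps amplitudes to amplitudes multiplied by $R^{-1/2}(R+|\xi|)^2$. In case (i), each term of the Neumann series around the constant $p_k(y,\xi)$ therefore gains $R^{-\sigma/2}$. We truncate the series after a number of terms that tends to infinity slowly with $R$, as in Borel's lemma.

In case (ii), put $z=R^{1/2}(x-y)$ and $D=-i\partial_z$. Then
\begin{equation}\label{model}
e^{-i\xi\cdot x}P_ke^{i\xi\cdot x}=R^{3/2}(\mathsf a+R^{-1/2}\mathsf b),\qquad\mathsf a=R^{-3/2}p_k(y,\xi)+v\cdot D+b\cdot z,
\end{equation}
where $v=R^{-1}\partial_\xi p_k$ and $b=R^{-2}\partial_xp_k$. We cut off the coefficients of $\mathsf b$ outside $|z|\le2\ln R$. Then $\mathsf b$ is bounded on the Schwartz space $\mathcal S$, uniformly in $R$.

Freeness says that the constant $[\mathsf a,\mathsf a^*]=2\re(i\bar v\cdot b)$ is at least $c$. Let $Q=(\mathsf a\mathsf a^*)^{-1}$. The operators $\mathsf a_1Q\mathsf a_2$, with $\mathsf a_1,\mathsf a_2\in\{1,\mathsf a,\mathsf a^*\}$, are uniformly bounded on $L^2$. The algebra they generate is stable under commutation with $z$ and $D$. So the right inverse $\mathsf a^*Q$ of $\mathsf a$ is bounded on $\mathcal S$, uniformly in the constant term of $\mathsf a$.

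Conjugation by $e^{c|z|^2}$, with $c$ small, keeps the commutator positive. Hence $\mathsf a$ also has a uniformly bounded right inverse $T_\xi$ on $e^{-c|z|^2}\mathcal S$. We sum the Neumann series for \eqref{model} as before and cut off at $|z|=\ln R$.
\end{proof}

We next construct a packet at a free point $(y,\xi)$ with $\xi\in\Sigma_k(y)$. Since $\re(i\bar v\cdot b)\ge c$, there is a bounded complex symmetric matrix $M$ with $Mv=ib$ and $\re M\ge c$; see \cite[Section 6.1]{H}. For $t\in[0,1]$, the function
\begin{equation}\label{gauss}
\alpha_0(z)=\exp\big(-\tfrac12Mz\cdot z+t\vartheta\cdot z\big),\qquad\vartheta=\hat\nu_k-i|\nu_k|\xi/|\xi|^2,
\end{equation}
solves $\mathsf a\alpha_0=0$, because $v\cdot\vartheta=0$.

We will use three thresholds $\delta_i=(\ln R)^{-C_i}$, with $1\ll C_0\ll C_1\ll C_2$. For periodic $V$, let $\|V\|$ be the sum of the moduli of its Fourier coefficients.

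\begin{lemma}\label{lem.packet}
Let $R=R_k(y)$. To every $\Gamma$-periodic $V$ with $\|V\|\le1$ and spectrum in $B_{2\delta_1R}$ one can assign a function $g[V]$, supported in $B(y,R^{-1/2}\ln R)$, with the following properties.
\begin{itemize}
\item[(i)] $g=g[0]$ is an atom, and $e^{-i\xi\cdot x}g=\alpha_0+O(R^{-1/2})$ with all derivatives in $z$.
\item[(ii)] $g[V]-g[V']$ is an atomic sum of mass at most $CR^{-3/2}\|V-V'\|$, with frequencies within $\delta_0R/10$ of $\xi$.
\item[(iii)] $(P_k+V)g[V]$ has negligible mass, and a negligible Lipschitz constant as a function of $V$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider formal sums $\sum_\eta\alpha_\eta(z)e^{i\eta\cdot x}$ with $\alpha_\eta\in e^{-c|z|^2}\mathcal S$. Let $T$ and $\mathsf b$ act on the term of frequency $\eta$ by the operators of the preceding proof at $(y,\eta)$. Let $V$ act by shifting frequencies. Define $g[V]$ by cutting off
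\begin{equation*}
\sum_{n=0}^{n(R)}\big(-T(R^{-1/2}\mathsf b+R^{-3/2}V)\big)^n(\alpha_0e^{i\xi\cdot x}),
\end{equation*}
where $n(R)\le\ln R$ tends to infinity slowly. All frequencies lie within $C\delta_1R\ln R$ of $\xi$, so they are free. The $n$th term is $O(R^{-n/2})$ in each seminorm, and each occurrence of $V$ carries a factor $R^{-3/2}$. Applying $P_k+V$ makes the sum telescope.
\end{proof}

\subsection{Selection of the packets}
A \emph{sheet} is a pair $a=(k,n)$ with $n\in\Gamma$. An object with subscript $a$ is the translate of the object with subscript $k$; for instance, $\varphi_a(x)=\varphi_k(x+n)$ and $\lambda_a=\lambda_k$. At a given point, at most $C(\ln R)^{d+1}$ sheets have level at most $R$.

For each $k$, cover $\{\dist(x,\Gamma)\ge r_0\}$ with bounded overlap by balls $B(y,R_k(y)^{-1/2})$ centered in this set. At each center $y$ we place a \emph{cluster} of $J=\lceil\ln^2R\rceil$ packets, where $R=R_k(y)$. Their parameters $(\xi,t)$ are chosen independently and uniformly from the set \eqref{cap} and from $[0,1]$. With each packet $j$ we include its complex conjugate $\bar j$, of frequency $-\xi_j$. By translation we obtain packets on all sheets.

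The \emph{neighbors} of the cluster are the packets, on any sheet, that have level at most $R\ln R/\delta_1$ and whose supports meet $B(y,R^{-1/2}\ln^2R)$. Their number is bounded by a power of $\ln R$ independent of $C_2$. The number of those with level at most $CR$ is bounded by a power that depends only on $d$.

We delete a packet $j$ of the cluster, together with $\bar j$, if $|\xi_j-\xi_m|<\delta_0R$ for some neighbor $m\ne j$. Thus
\begin{equation}\label{isol}
|\xi_j-\xi_m|\ge\delta_0R\qquad\text{for distinct neighboring retained packets.}
\end{equation}

Let the cluster be on sheet $a$. For a sheet $b$ and a covector $\zeta$, put
\begin{equation*}
\mathsf m_b(\zeta)=\sup_{\eta\in\Sigma_a(y)}|p_b(y,\zeta-\eta)|.
\end{equation*}
We claim that
\begin{equation}\label{geom}
\mathsf m_b(\zeta)\ge cR\min\big\{R,\ |\zeta|+\min_\pm|\bv_a\pm\bv_b|\big\}.
\end{equation}
Indeed, on $\Sigma_a(y)$ the function
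\begin{equation}\label{affine}
p_b(y,\zeta-\eta)=|\zeta|^2+\tau_a^2-\tau_b^2+2i\langle\zeta,\nu_b\rangle-2\langle\zeta+i\nu_b,\eta\rangle
\end{equation}
is affine in $\eta$. Suppose that it is bounded by $Rs$ with $s\le cR$. Its constant term is then at most $Rs$, so $\tau_b\ge\tau_a/2$. The projections of $\zeta$ and $\nu_b$ onto $\nu_a^\perp$ are $O(s)$. It follows in turn that $\hat\nu_b=\pm\hat\nu_a+O(s/R)$, that $|\zeta|\le Cs$, and that $|\tau_a-\tau_b|\le Cs$. This proves \eqref{geom}.

We say that a packet $j$ of the cluster is \emph{good for} $\xi$ if
\begin{equation*}
|\xi-\xi_j|\ge\delta_0R,\qquad|p_a(y,\xi-2\xi_j)|\ge\delta_2R^2,
\end{equation*}
and if, for every neighbor $m\ne j,\bar j$, with $b$ denoting the sheet of $m$,
\begin{equation}\label{good}
|p_b(y,\xi+\xi_m-\xi_j)|\ge\delta_2\,\mathsf m_b(\xi+\xi_m).
\end{equation}

\begin{lemma}\label{lem.select}
There is $c_1>0$ such that, if $l_1$ is large, the packets can be chosen so that every cluster contains the following retained packets.
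\begin{itemize}
\item[(i)] For each $\xi\in\Z^d$ with $|\xi|\le R^2$, a packet that is good for $\xi$.
\item[(ii)] A packet, called the \emph{hub}, that is good for the frequencies of all neighbors on other sheets.
\item[(iii)] For each ball of radius $3c_1R^{-1/2}$ in $B(y,2R^{-1/2})$, a family of $d+1$ packets for which the system
\begin{equation*}
\sum_j\alpha_j=Y,\qquad\sum_j\alpha_j\frac{\nabla g_j}{g_j}=X
\end{equation*}
is solved on that ball by $\alpha=\mathsf M(x)(Y,R^{-1/2}X)$, where $|\partial^\gamma\mathsf M|\le C_\gamma R^{|\gamma|/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
On a sphere of dimension $d-2\ge1$, an affine function is smaller than $\delta$ times its supremum on a set of relative measure at most $C\delta^{1/2}$. This applies to \eqref{affine}. It also applies to $p_a(y,\xi-2\eta)$, whose mean has real part at least $3\tau_a^2$.

Fix requirement (ii), or requirement (i) for one $\xi$. Call a packet bad if it is deleted or fails this requirement. If $C_0$ and $C_2$ are large, the conditional probability that a packet is bad, given all other parameters, is at most $1/\ln R$.

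Each individual failure involves at most one other packet of the same cluster, and a graph of out-degree at most one is $3$-colorable. Suppose that at least $J/(4d+4)$ packets are bad. Then there is a set of at least $J/(12d+12)$ packets, each having a failure that involves no other member of the set. For a fixed set, these events are independent conditionally on the parameters outside it. The probability in question is therefore at most $2^J(\ln R)^{-J/(12d+12)}$, which is negligible.

For (iii), fix $x\in B(y,2R^{-1/2})$ and let $\pi$ be the projection onto $\nu_a(y)^\perp$. By \eqref{gauss},
\begin{equation*}
\Big(1,\ R^{-1}\pi\frac{\nabla g_j}{g_j},\ R^{-1/2}\Big\langle\frac{\nabla g_j}{g_j},\hat\nu_a(y)\Big\rangle\Big)=\big(1,\ i\xi_j/R,\ t_j+\beta_j\big)+O(R^{-1/2}),
\end{equation*}
where $\beta_j$ is bounded and independent of $t_j$. With probability at least $3/4$, the determinant of $d+1$ such vectors has modulus at least $c$. To see this, first choose $d$ affinely independent frequencies, and then vary the last $t_j$. The lower bound persists on a ball of radius $cR^{-1/2}$.

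Divide the cluster into groups of size $d+1$. Except with probability $e^{-cJ}$, at least half of the groups have this property. One of these contains no deleted packet, by the preceding estimate. A bounded number of points $x$ suffices. Finally, the number of clusters and requirements of level at most $R$ is polynomial in $R$. So the total failure probability is less than one if $l_1$ is large.
\end{proof}

We fix such a choice and use only retained packets from now on. Let $R_j$ be the level of packet $j$. For a real periodic $V$ put
\begin{equation}\label{defW}
V_j^\flat=\chi_0\big(-i\nabla/(\delta_1R_j)\big)V,\qquad V_j^\sharp=V-V_j^\flat,\qquad W_a[V]=\sum_{j\text{ on }a}g_j[V_j^\flat].
\end{equation}
We write $W_a^0=W_a[0]$. These functions are real and vanish on $B_{r_0/2}+\Gamma$.

\section{The linear correction}

Errors will be measured against a negligible function $\omega(R)=\exp(-\int_1^Rn(r)\,dr/r)$, where $n(r)$ increases to infinity and $n(r)\le\ln\ln r$ for large $r$. For large $R$, the function $R^{10d}\omega(R)$ decreases, and
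\begin{equation}\label{omega}
\omega(R/C)\lesssim\omega(R),\qquad\omega(R/\ln^CR)\le R^\sigma\omega(R).
\end{equation}
We let $n$ grow so slowly that $R^{-10d}\omega(R)$ eventually dominates three negligible quantities:
\begin{itemize}
\item the bounds in Lemma \ref{lem.packet}(iii);
\item $e^{-c\ln^2R}$, for each $c>0$;
\item the $L^1$ and $L^\infty$ norms, on $\{|\eta|\ge R^{3/4}\}$, of the Fourier transforms of the amplitudes of level at most $R$ that occur below.
\end{itemize}
This is not circular, since the bounds on those amplitudes do not depend on $\omega$. Only their masses do.

For two different sheets $a,b$, put
\begin{equation*}
R=R_a+R_b,\qquad\omega_{ab}=\omega(\min(R_a,R_b)),\qquad\Phi=\tilde\varphi_a+\tilde\varphi_b,
\end{equation*}
where $\tilde\varphi_k=l_k\tilde\varphi$. Define
\begin{equation*}
\cD(X,Y)=-\nabla\cdot X+(\lambda_b-\lambda_a)Y,\qquad\cB(w,w')=\big(A_0(w'\nabla w-w\nabla w'),\ \rho ww'\big).
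\end{equation*}
For any potential $V$, Green's identity reads
\begin{equation}\label{green}
\cD\cB(w,w')=w'(\cL+V-\lambda_a\rho)w-w(\cL+V-\lambda_b\rho)w'.
\end{equation}
We abbreviate $\cB_{ab}(u,u')=\cB(e^{-\varphi_a}u,e^{-\varphi_b}u')$. Each unordered pair of sheets is ordered once, in a translation-invariant way. All constructions below commute with translations by $\Gamma$.

The resonances that cannot be avoided occur in the sets
\begin{equation*}
Z_{ab}^s=\big\{x:|\bv_a+\bv_b|\le R^{1/2+s\sigma},\ \dist(x,\Gamma)\ge(3-s/2)r_0\big\},\qquad0<s\le4.
\end{equation*}
On these sets $R_a\asymp R_b$. We say that $(X,Y)$ has \emph{small averages} if, for every amplitude $\alpha$ centered at a point of $Z_{ab}^{1/4}$,
\begin{equation}\label{average}
R^{d/2}\Big|\int\alpha e^\Phi(X,RY)\Big|\lesssim R^{-1}\omega_{ab}.
\end{equation}

The main result of this section is the following.

\begin{theorem}\label{thm.linear}
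Let $e_k$ be real functions supported in $\{|x|\ge r_0/8\}$, with $[e_k]\le\omega(R_k)$. For each pair $a,b$, let $X,Y$ be real and satisfy, in $Z_{ab}^4$,
\begin{equation}\label{compat}
\begin{gathered}
|X|+R|Y|\le R^{-1/2}\omega_{ab}e^{-\Phi},\\
e^\Phi\cD(X,Y)=W_b^0e_a-W_a^0e_b+h,\qquad[h]\le R^{-1}\omega_{ab}.
\end{gathered}
\end{equation}
If $l_1$ is large, there are a real periodic function $V$ and real functions $u_k$, supported in $\{|x|>r_0/10\}$, with the following properties.
\begin{itemize}
\item[(i)] $V$ is an atomic sum supported in $\{\dist(x,\Gamma)\ge r_0\}$. Its atoms of level in $[R,2R]$ have frequencies at most $CR$. Those centered in any ball of radius $R^{-1/2}$ have total mass at most $R^{3/5}\omega(R)$.
\item[(ii)] $R_k[u_k]+[\nabla u_k]\le R_k^{1/6}\omega(R_k)$.
\item[(iii)] $\big[e_a+P_au_a+\sum_{j\text{ on }a}V_j^\sharp g_j\big]\le R_a^{-1/2}\omega(R_a)$.
\item[(iv)] $(X,Y)+\cB_{ab}(u_a,W_b^0)+\cB_{ab}(W_a^0,u_b)$ has small averages.
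\end{itemize}
\end{theorem}

\begin{proof}
It suffices to find complex $V,u_k$ and take real parts. A \emph{cell} is a ball of radius $c_1R^{-1/2}$. We use partitions of unity $\{\theta\}$ subordinate to cells with bounded overlap. For each $\theta$, let $\tilde\theta$ be a cutoff equal to $1$ on the cell and supported in its double. The packets of a cluster whose ball contains the center of a cell are bounded below on the doubled cell, so we can divide by them.

Let $\Pi_s$ be the Fourier projection onto $\{|\eta|\le2R^{1/2+s\sigma}\}$. Write $f\sim_s0$ at $y$ if, for every amplitude $\alpha$ centered at $y$, the function $\widehat{\alpha f}$ is a negligible multiple of $\omega(R)$ on $\{|\eta|\le R^{1/2+s\sigma}\}$. This relation is preserved by differentiation and by multiplication by amplitudes. For the functions below, $\tilde\theta\Pi_s(\theta f)\sim_s\theta f$.

\smallskip
\textbf{Step 1: The fluxes.} For each pair, cover $Z_{ab}^3$ by cells and put
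\begin{equation*}
(X_\theta,Y_\theta)=\tilde\theta\,\Pi_3\big(\theta e^\Phi(X,Y)\big).
\end{equation*}
By Plancherel's theorem, $X_\theta$ and $RY_\theta$ have mass $\lesssim R^{-1/2+2d\sigma}\omega(R)$. Choose $d+1$ packets on sheet $b$ by Lemma \ref{lem.select}(iii), and solve
\begin{equation*}
\sum_j\alpha_j=-Y_\theta,\qquad2\sum_j\alpha_j\frac{\nabla g_j}{g_j}=A_0^{-1}X_\theta-(\nabla+\nu_b-\nu_a)Y_\theta.
\end{equation*}
Add $\sum_j\alpha_j/g_j$ to $u_a$. Its mass is $\lesssim R^{-1+2d\sigma}\omega(R)$. Since $\rho=1$ here, a direct calculation gives
\begin{equation*}
e^\Phi\sum_j\cB_{ab}(\alpha_j/g_j,g_j)=-(X_\theta,Y_\theta).
\end{equation*}
All other products in (iv), including those that come from other pairs, have frequencies $\gtrsim R$ by \eqref{isol}. So at this stage
\begin{equation}\label{fluxzero}
e^\Phi\big((X,Y)+\cB_{ab}(u_a,W_b^0)+\cB_{ab}(W_a^0,u_b)\big)\sim_30\qquad\text{on }Z_{ab}^{5/2}.
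\end{equation}

Put $e_a^1=e_a+P_au_a$. The new atoms have frequencies within $CR^{1/2+3\sigma}$ of $\Sigma_a$. Therefore
\begin{equation}\label{e1}
[e_a^1]\lesssim R_a^{1/2+3d\sigma}\omega(R_a).
\end{equation}
Apply $e^\Phi\cD e^{-\Phi}$ to \eqref{fluxzero}. By \eqref{green}, \eqref{compat} and Lemma \ref{lem.packet}(iii),
\begin{equation}\label{cancel}
W_b^0e_a^1-W_a^0e_b^1+h\sim_30\qquad\text{on }Z_{ab}^{5/2}.
\end{equation}

\smallskip
\textbf{Step 2: Removing a source by a packet.} Let $s$ be an atomic sum of level $R$, supported in a doubled cell, which is part of the error on sheet $a$. Let $j$ be a packet of a cluster covering this cell. Suppose that the frequencies of $s/g_j$ have length between $\delta_0R/2$ and $CR$. To \emph{remove $s$ by $j$} means to add the periodization of $-s/g_j$ to $V$.

Each packet $m$ then contributes the term $-(s/g_j)_m^\sharp g_m$ to the error on its own sheet. Up to negligible terms, this contribution is as follows.
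\begin{itemize}
\item If $R_m\le CR$, it equals $-sg_m/g_j$, because $\delta_1\ll\delta_0$. In particular, the term $m=j$ cancels $s$.
\item If $R_m\le R\ln R/\delta_1$, it is an atomic sum with the frequencies, support and mass bound of $sg_m/g_j$. This follows by Taylor expansion of the multiplier in \eqref{defW}.
\item If $R_m$ is larger, it is negligible at level $R_m$. By the choice of $\omega$, the sum of all such terms is admissible in (iii).
\end{itemize}
Whenever a contribution consists of elliptic atoms, we cancel it at once by adding to $u$ the function given by Lemma \ref{lem.local}(i).

\smallskip
\textbf{Step 3: The resonant frequencies.} For each pair, cover $Z_{ab}^2$ by cells. Fix a cell, and consider the packets $m$ on $a$ or $b$ whose supports are within distance $R^{-1/2}\ln R$ of it. For $m$ on $b$, put
\begin{equation*}
s_m=\tilde\theta\,e^{-i\xi_m\cdot x}\,\Pi_2\big(\theta e^{i\xi_m\cdot x}e_a^1\big),
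\end{equation*}
and regard it as a source on $a$. For $m$ on $a$, define a source $s_m$ on $b$ in the same way, using $e_b^1$. Let $j_a,j_b$ be the hubs of clusters on $a,b$ that cover the cell.

For $m$ on $a$, remove $s_m$ by $j_b$. The hub is good for $-\xi_m$. By \eqref{isol} and \eqref{geom}, the contributions of all packets other than $j_b$ and $m$ have symbols of size $\gtrsim R^2$, so they are elliptic. What remains is the source $-s_mg_m/g_{j_b}$ on $a$.

For $m$ on $b$, remove $s_m$ by $j_a$. This leaves the source $-s_mg_m/g_{j_a}$ on $b$, with frequencies near $-\xi_{j_a}$. Remove that source by $j_b$. What remains is $s_mg_m/g_{j_b}$ on $a$.

Thus all the $s_m$ have been replaced by the single source $\gamma/g_{j_b}$ on $a$, where
\begin{equation*}
\gamma=\sum_{m\text{ on }b}s_mg_m-\sum_{m\text{ on }a}s_mg_m\ \sim_2\ \theta\big(W_b^0e_a^1-W_a^0e_b^1\big)\ \sim_2\ -\theta h.
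\end{equation*}
The last relation is \eqref{cancel}.

Let $e_a^2$ be the error after this has been done for all cells and pairs, with negligible terms omitted. It still satisfies \eqref{e1}. Let $y\in Z_{ab}^{3/2}$, and let $m$ be a packet on $b$ whose support meets a cell centered at $y$. Near the frequency $-\xi_m$, we have subtracted all of $e_a^1$, and we have added at most the sources $\gamma/g_m$. Other pairs do not affect this frequency, by \eqref{isol}. Hence
\begin{equation}\label{critical}
e^{i\xi_m\cdot x}e_a^2\sim_{3/2}h_m\quad\text{at }y,\qquad[h_m]\lesssim R^{-1}\omega(R).
\end{equation}
The same holds with $a$ and $b$ interchanged.

\smallskip
\textbf{Step 4: The remaining frequencies.} Decompose $e_a^2$ into atoms, using cells of level $R=R_a$ and Fourier inversion. Consider one atom, with center $y$ and frequency $\xi$. If it is elliptic, apply Lemma \ref{lem.local}(i). Otherwise $\xi$ is within $CR^{1/2+\sigma/2}$ of $\Sigma_a(y)$. If $\dist(y,\Gamma)\le11r_0/4$, apply \eqref{free} and Lemma \ref{lem.local}(ii).

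For the other atoms we use the first applicable case below. Here $m$ ranges over the packets whose supports meet the doubled cell, and $b$ is the sheet of $m$, possibly $a$ itself.

\emph{Case 1:} $|\xi+\xi_m|+|\bv_a-\bv_b|\le R^{1/2+\sigma}$ for some $m$. Since $\xi_m$ was chosen in \eqref{cap} and $\Theta$ is the same for all sheets, $(y,\xi)$ is free by \eqref{free}. Apply Lemma \ref{lem.local}(ii).

\emph{Case 2:} $|\xi+\xi_m|+|\bv_a+\bv_b|\le R^{1/2+\sigma}$ for some $m$. Then $y\in Z_{ab}^{3/2}$. By \eqref{critical}, these atoms have total mass $\lesssim R^{-1}\omega(R)$ in each cell. We leave them in the error.

\emph{Case 3:} Neither inequality holds for any $m$. Remove the atom by a packet $j$ that is good for a lattice point nearest to $\xi$. By \eqref{geom} and the definition of a good packet, all contributions with $m\ne j$ have symbols of size $\gtrsim R^{3/2+\sigma}$. So they are elliptic.

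\smallskip
We now check the conclusions. At level $R$, the sources have local mass $\lesssim R^{1/2+3d\sigma}\omega(R)$, and the numbers of relevant sheets and packets are $\lesssim1$. Lemma \ref{lem.local} gains $R^{-3/2}$. Contributions to sheets of higher level cost at most a factor $R^\sigma$, by \eqref{omega}. Contributions to a sheet of lower level $R'$ come from $\lesssim(R/R')^{d/2}$ cells, and they are summable over dyadic $R$ because $R^{10d}\omega(R)$ decreases. Since $3d\sigma=3/100$, we obtain (i)--(iii).

For (iv), it remains to see that Steps 3 and 4 change the averages only by negligible multiples of $\omega$. Near $Z_{ab}^{1/4}$, the packet frequencies of $b$ lie within $CR^{1/2+\sigma/4}$ of $\Sigma_a$. An elliptic atom of level $R'\gtrsim R$ has frequency at distance $\gtrsim(R')^{1/2+\sigma/2}$ from $\Sigma_a$. So its products with these packets have negligible averages. An atom in Case 1 has frequency near that of a packet on a sheet other than $b$, and \eqref{isol} applies. The atoms with $\dist(y,\Gamma)\le11r_0/4$ are supported away from $Z_{ab}^{1/4}$. Thus (iv) follows from \eqref{fluxzero}.
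\end{proof}

\section{Gluing to the resonator}

Fix decreasing radii $r_k$ and numbers $s_k>0$ such that the intervals $[r_k-2s_k,r_k+2s_k]$, $k\ge1$, are disjoint and lie in $(r_0/4,r_0/2)$. Normalize $U_k$ so that its radial factor equals $e^{-\varphi_k}$ at $r=r_k$. By \eqref{riccati} and Lemma \ref{lem.weight}(i), this factor is exponentially smaller than $e^{-\varphi_k}$ near $r_k+s_k$ and beyond. It is exponentially larger than $e^{-\varphi_k}$ on the thin shell
\begin{equation*}
D_k=\big\{x:\big||x|-r_k+s_k\big|<l_k^{-2}\big\}.
\end{equation*}

Let $\chi_k\in C_c^\infty(B_{r_k+2s_k})$ equal $1$ on $B_{r_k+s_k}$. Let $\theta_k$ be a radial function that increases from $0$ to $1$ across the middle half of $D_k$. For $l_k$ large,
\begin{equation}\label{fk}
f_k=e^{\varphi_k}[\cL,\chi_k]U_k\qquad\text{satisfies}\qquad[f_k]\le R_k^{-1}\omega(R_k).
\end{equation}
Given functions $q_k$ supported in $D_k$, we write
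\begin{equation*}
q=\sum_{n\in\Gamma}\sum_{j\ge1}q_j(\cdot+n),\qquad q^k=q-\sum_{j\ge k}q_j.
\end{equation*}

\begin{lemma}\label{lem.glue}
Suppose that $l_k$ increases fast enough. To each sequence of real $C^1$ functions $u=(u_k)$ with $\|u\|_D:=\sup_k\sup_{D_k}|u_k|\le1$, one can assign real functions $q_k\in C_c^\infty(D_k)$ and $\cU_k\in C_c^1(B_{r_0/2})$ with the following properties.
\begin{itemize}
\item[(i)] $\sum_k\|q_k\|_{C^{k+d}}\le1$ and $\|\cU_k\|_{C^1}\le e^{C_*l_k}$. For two sequences $u,u'$, the differences satisfy the same bounds multiplied by $\|u-u'\|_D$.
\item[(ii)] $\|\cU_k\|_{L^2(B_{r_0/4})}\ge e^{-Cl_k}$.
\item[(iii)] If $e_k=(P_k+q^k)u_k+f_k$ is bounded on $D_k$, then in $B_{r_0/2}$
\begin{equation*}
(\cL+q-\lambda_k\rho)\big(\theta_ke^{-\varphi_k}u_k+\cU_k\big)=\theta_ke^{-\varphi_k}e_k+O\big(l_k^C\sup_{D_k}|e_k|\big).
\end{equation*}
\end{itemize}
\end{lemma}

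\begin{proof}
Fix $k$, and first regard $q'=\sum_{j>k}q_j$ as given. Choose a ball $B_r$, with $r_0/2<r<r_0$, on which $\cL-\lambda_k\rho$ is invertible under Dirichlet conditions. If $\|q'\|_\infty$ is small in terms of $l_k$, a Neumann series gives a real $\zeta$ with
\begin{equation*}
(\cL+q'-\lambda_k\rho)(U_k+\zeta)=0\quad\text{in }B_r,\qquad\|\zeta\|_{C^1}\le C(l_k)\|q'\|_\infty\le e^{-l_k^2}.
\end{equation*}

Let $v=e^{-\varphi_k}u_k$. Let $\tilde v$ solve $(\cL-\lambda_k)\tilde v=0$ in $D_k$, with $\tilde v=v$ on $\partial D_k$. The shell is much thinner than $\lambda_k^{-1/2}$, so $|\tilde v|\le C\sup_{D_k}|v|$. In $D_k$ put
\begin{equation*}
w=U_k+\theta_k\tilde v+(1-\theta_k)\zeta,\qquad F=(\cL-\lambda_k)w=[\cL,\theta_k](\tilde v-\zeta).
\end{equation*}
The function $F$ is smooth and compactly supported in $D_k$.

The energy estimate for the ordinary differential equation of $H_l$ gives $|H_l|+|\nabla H_l|\ge l^{-C}$. Let $m$ be the radial factor of $U_k$ at $r_k-s_k$, so that $m\ge e^{c_kl_k}e^{-\varphi_k}$ on $D_k$ with $c_k>0$. On the middle half of $D_k$, interior estimates yield
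\begin{equation}\label{shell}
|w|+|\nabla w|\ge l_k^{-C}m,\qquad|\partial^\gamma w|\le l_k^{C_\gamma}m,\qquad|\partial^\gamma F|\le l_k^{C_\gamma}e^{-c_kl_k}m.
\end{equation}
Define $\alpha=F/(2w^2+2|\nabla w|^2)$. Since $\cL=-\Delta$ here,
\begin{equation*}
(\cL-\lambda_k)(w+\alpha w^2)=wH,\qquad H=2\alpha w-2\alpha\Delta w-4\nabla\alpha\cdot\nabla w-(\Delta\alpha+\lambda_k\alpha)w.
\end{equation*}
We set
\begin{equation*}
q_k=-\frac H{1+\alpha w},\qquad\cU_k=\chi_kU_k+(1-\theta_k)\zeta+\alpha w^2.
\end{equation*}
Then $w+\alpha w^2$ solves the equation with potential $q_k$ in $D_k$. Consequently, the remainder in (iii) is supported in $D_k$ and equals $([\cL,\theta_k]+q_k\theta_k)(v-\tilde v)$. The function $v-\tilde v$ solves the Dirichlet problem in $D_k$ with right side $e^{-\varphi_k}e_k$. This gives (iii).

It remains to define all the $q_k$ simultaneously. Let $\epsilon_1=1/2$. Given $\epsilon_k$, use \eqref{shell} to choose $l_k$ so large that $\|q_k\|_{C^{k+d}}\le\epsilon_k$, with Lipschitz constant at most $\epsilon_k/2$ in $u_k$. Then choose $\epsilon_{k+1}\le\epsilon_k/2$ so small that every $q'$ with $\|q'\|_\infty\le2\epsilon_{k+1}$ is allowed above. We also require that $2\epsilon_{k+1}$ times the Lipschitz constants of $q_k$ and $\cU_k$ in $q'$ be at most $\epsilon_k/2$.

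The resulting map on sequences $(q_k)$ is a contraction, with constant $1/2$, on the unit ball of the norm $\sup_k\epsilon_k^{-1}\|q_k\|_{C^{k+d}}$. Its fixed point satisfies (i). Property (ii) holds because $\cU_k=U_k+\zeta$ in $B_{r_0/4}$.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}

Theorem \ref{thm.linear} needs a small flux as input, but its output is a flux that only has small averages on $Z_{ab}^{1/4}$. The next lemma closes this gap. Let $R_{\min}=R_aR_b/R\asymp\min(R_a,R_b)$.

\begin{lemma}\label{lem.flux}
Let $I=\cD(X,Y)$ on $\R^d$. Suppose that $(X,Y)$ has small averages and that
\begin{equation}\label{fluxhyp}
|I|\lesssim R_{\min}^{-1/4}\omega_{ab}e^{-\Phi},\qquad|X|+|Y|\le R^2e^{-\Phi}.
\end{equation}
If $l_1$ is large, then $I=\cD(X',Y')$ with $|X'|+R|Y'|\le\frac12R^{-1/2}\omega_{ab}e^{-\Phi}$.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_b-\lambda_a$. By the Hahn--Banach theorem, it suffices to show that $|\int I\mu|\le o(1)\|\mu\|_*$ as $l_1\to\infty$, where $\mu\in C_c^\infty(\R^d)$ and
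\begin{equation*}
\|\mu\|_*=\int R^{-1/2}\omega_{ab}e^{-\Phi}\big(|\nabla\mu|+R^{-1}|\lambda||\mu|\big).
\end{equation*}
Let $T=R^{7/4}R_{\min}^{-1/4}$. If $\mu$ is supported where $|\lambda|\ge T$, the estimate follows from the first bound in \eqref{fluxhyp}. Multiplication by a smooth cutoff in the variable $|\lambda|/T$ is bounded for $\|\cdot\|_*$. So we may assume that $|\lambda|\le2T$ on the support of $\mu$.

We claim that, at each point $y$ of this support with $|\nabla\Phi|\le cR$,
\begin{equation}\label{dich}
R_a\asymp R_b\qquad\text{and}\qquad\dist(y,\Gamma)>3r_0.
\end{equation}
Call a sheet $(k,n)$ central if $|y+n|\le3r_0$. If $a,b$ have the same index $k$, neither is central, by \eqref{largeL}. If their indices differ, then $|\lambda|\ge cl_k^2$ for both indices. A central sheet would then have level at most $CR^{7/8}$, and the other sheet would force $|\nabla\Phi|\ge cR$. So neither sheet is central, and \eqref{dich} follows from Lemma \ref{lem.weight}(i) and (iii).

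Put $s=R^{-1/2}|\nabla\Phi|$. If $s(y)\le\ln R$, then \eqref{dich} gives $|\lambda|\le CR^{3/2}$. Hence $|\bv_a+\bv_b|\lesssim R^{1/2}$, and $y\in Z_{ab}^{1/4}$.

Fix a smooth probability density $\phi$ supported in $B_1$. For a small constant $c$ and $0\le t\le1$, define
\begin{equation*}
\Psi_t(x,z)=x+t\big(-cR^{-1}\nabla\Phi+R^{-1/2}z\big),\qquad\mu'(x)=\int\mu(\Psi_1(x,z))\phi(z)\,dz,
\end{equation*}
with $R$ and $\nabla\Phi$ evaluated at $x$. The maps $\Psi_t(\cdot,z)$ are uniformly bi-Lipschitz diffeomorphisms. The quantities $R_a$, $R_b$ and $1+s$ are comparable at $x$ and at $\Psi_t(x,z)$. By Taylor's formula,
\begin{equation}\label{descent}
e^{-\Phi(x)}\le Ce^{-\Phi(\Psi_t)}e^{-cts^2},\qquad|\partial_t\Psi_t|\le CR^{-1/2}(1+s).
\end{equation}
Write $\mu-\mu'$ as an integral in $t$ and change variables. This gives
\begin{equation*}
\Big|\int I(\mu-\mu')\Big|\le C\int\frac{(\ln R)^CR_{\min}^{-1/4}}{1+s}\,R^{-1/2}\omega_{ab}e^{-\Phi}|\nabla\mu|.
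\end{equation*}
By \eqref{dich}, either $R_{\min}\asymp R$ or $s\ge cR^{1/2}$. So the fraction is $o(1)$.

Next, $\int I\mu'=\int(X\cdot\nabla\mu'+\lambda Y\mu')$. Differentiating under the integral and then substituting $y=\Psi_1(x,z)$, we obtain
\begin{equation*}
\mu'(x)=\int K_0(x,y)\mu(y)\,dy,\qquad\nabla\mu'(x)=\int K_1(x,y)\nabla\mu(y)\,dy.
\end{equation*}
Here $K_0=R(x)^{d/2}\phi(z)$ and $K_1=(\partial_x\Psi_1)^{T}K_0$, evaluated at $z=z(x,y)$.

We integrate first in $x$. If $s(y)>\ln R$, we use \eqref{fluxhyp} and \eqref{descent}. They give the factor $R^2e^{-c\ln^2R}$, which is at most $R^{-3}\omega_{ab}$. If $s(y)\le\ln R$, then $y\in Z_{ab}^{1/4}$, and $R^{-d/2}e^{\Phi(y)-\Phi(x)}K_i(x,y)$ is an amplitude centered at $y$. So \eqref{average} applies and gains a factor $\lesssim R^{-1/2}$. In both cases the contribution is $o(1)\|\mu\|_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
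The data $A_0,\varphi,\rho,L$ and $\omega$ do not depend on $(l_k)$. Choose $l_1$ large, choose the sequence so that \eqref{fk} and Lemma \ref{lem.glue} hold, and then select the packets.

\smallskip
\textbf{Step 1: The iteration.} Given $V$ and $u=(u_k)$, let $q$ and $\cU_k$ be given by Lemma \ref{lem.glue}, and set
\begin{equation*}
w_k=\theta_ke^{-\varphi_k}(W_k[V]+u_k)+\cU_k,\qquad F_k=(\cL+V+q-\lambda_k\rho)w_k.
\end{equation*}
We say that $(V,u)$ has \emph{error at most $t$} if the following two conditions hold.
\begin{itemize}
\item[(a)] There are real $e_k$, supported in $\{|x|\ge r_0/8\}$, with $[e_k]\le t\,\omega(R_k)$ and
\begin{equation}\label{resid}
e_k=(P_k+V+q^k)(W_k[V]+u_k)+f_k\qquad\text{for }|x|\ge r_0/5.
\end{equation}
\item[(b)] For each pair of sheets there are real $X,Y$ on $\R^d$ with
\begin{equation*}
w_bF_a-w_aF_b=\cD(X,Y),\qquad|X|+R|Y|\le tR^{-1/2}\omega_{ab}e^{-\Phi}.
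\end{equation*}
\end{itemize}

All pairs $(V,u)$ below satisfy the bounds (i) and (ii) of Theorem \ref{thm.linear}, multiplied by $2$. By the choice of $\omega$, these bounds imply $\|V\|\le1$, $\|u\|_D\le1$ and $[V_j^\sharp]\le R_j^{2/3}\omega(R_j)$. Lemmas \ref{lem.packet} and \ref{lem.glue} then give
\begin{equation}\label{wbound}
|w_k|+R_k^{-1}|\nabla w_k|\lesssim e^{-\tilde\varphi_k}.
\end{equation}
Moreover $F_k=e^{-\varphi_k}e_k$ outside $B_{r_0/2}$. Inside this ball, $|F_k|\le e^{-\tilde\varphi_k}\sup_{B_{r_0/2}}|e_k|$.

We start with $V=0$ and $u=0$. By \eqref{fk} and Lemma \ref{lem.packet}(iii), $[e_k]\le R_k^{-1/4}\omega(R_k)$. The flux $\cB(w_a,w_b)$ has small averages by \eqref{isol}. So \eqref{green} and Lemma \ref{lem.flux} show that the error is at most $1$.

Suppose that $(V,u)$ has error at most $t\le1$. On $Z_{ab}^4$, condition (b) gives \eqref{compat} with all bounds multiplied by $t$, where
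\begin{equation*}
h=(W_b[V]-W_b^0+u_b)e_a-(W_a[V]-W_a^0+u_a)e_b.
\end{equation*}
Let $(\dot V,\dot u)$ be the correction given by Theorem \ref{thm.linear}, whose bounds are likewise multiplied by $t$. We show that $(V+\dot V,u+\dot u)$ has error at most $t/2$.

Since $q^kW_k[V]=0$, the right side of \eqref{resid} equals
\begin{equation*}
\sum_j(P_k+V_j^\flat)g_j[V_j^\flat]+\sum_jV_j^\sharp g_j[V_j^\flat]+P_ku_k+(V+q^k)u_k+f_k.
\end{equation*}
Its increment is $P_k\dot u_k+\sum_j\dot V_j^\sharp g_j$ plus the increments of the following three expressions. We list the bounds for these increments in the norm $[\,\cdot\,]$, up to logarithms:
\begin{align*}
&\textstyle\sum_j(P_k+V_j^\flat)g_j[V_j^\flat]&&tR_k^{-10}\omega(R_k),\\
&\textstyle\sum_jV_j^\sharp(g_j[V_j^\flat]-g_j)&&tR_k^{2/3-3/2}\omega(R_k),\\
&(V+q^k)u_k&&tR_k^{-5/6}\omega(R_k).
\end{align*}
They follow from Lemmas \ref{lem.packet} and \ref{lem.glue}(i). Add the remainder in Theorem \ref{thm.linear}(iii), and multiply by a fixed cutoff that vanishes on $B_{r_0/8}$ and equals $1$ outside $B_{r_0/5}$. We obtain new functions $e_k$ with
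\begin{equation}\label{newerror}
[e_k]\le tR_k^{-1/4}\omega(R_k).
\end{equation}
This proves (a) with $t/2$.

By \eqref{green}, the new value of $w_bF_a-w_aF_b$ is $\cD(\tilde X,\tilde Y)$, where $(\tilde X,\tilde Y)$ is $(X,Y)$ plus the increment of $\cB(w_a,w_b)$. The increment of $w_k$ satisfies \eqref{wbound} with an additional factor $t$. Hence $|\tilde X|+|\tilde Y|\le tR^2e^{-\Phi}$.

Near $Z_{ab}^{1/4}$, write $W_a=W_a[V]$ and decompose
\begin{align*}
\cB(w_a,w_b)={}&\cB_{ab}(u_a,W_b^0)+\cB_{ab}(W_a^0,u_b)+\cB_{ab}(W_a,W_b)\\
&+\cB_{ab}(u_a,W_b-W_b^0)+\cB_{ab}(W_a-W_a^0,u_b)+\cB_{ab}(u_a,u_b).
\end{align*}
The increments of the first two terms, together with $(X,Y)$, are controlled by Theorem \ref{thm.linear}(iv). The increment of the third term, multiplied by $e^\Phi$, has mass $\lesssim tR$ and frequencies $\gtrsim R$, by \eqref{isol} and Lemma \ref{lem.packet}(ii). Its averages are therefore at most $tR^{-1}\omega_{ab}$. The increment $(X'',Y'')$ of the second line satisfies
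\begin{equation*}
e^\Phi(|X''|+R|Y''|)\lesssim tR^{1/6-3/2}\omega_{ab}.
\end{equation*}
Thus $t^{-1}(\tilde X,\tilde Y)$ has small averages. By \eqref{wbound} and \eqref{newerror}, Lemma \ref{lem.flux} applies and proves (b) with $t/2$.

\smallskip
\textbf{Step 2: The limit.} We iterate with $t=1,1/2,1/4,\dots$. Since $\omega$ is negligible, the potentials $V$ converge in every $C^n$. The functions $u_k$ and $\cU_k$ converge in $C^1$, the potentials $q$ converge in every $C^n$, and $F_k\to0$. We obtain a smooth real periodic potential $\mathcal V=V+q$ and real solutions of
\begin{equation*}
(\cL+\mathcal V)w_k=\lambda_k\rho w_k\quad\text{in }\R^d.
\end{equation*}
They are smooth by elliptic regularity. By \eqref{wbound} and Lemma \ref{lem.glue}(ii),
\begin{equation}\label{final}
|w_k(x)|\le\exp\big(l_k(C-ce^{\beta|x|})\big),\qquad\|w_k\|_{L^2}\ge e^{-Cl_k}.
\end{equation}

\smallskip
\textbf{Step 3: Removing $\mathcal V$ and $\rho$.} Let $\phi_0>0$ be the periodic ground state, so that $(\cL+\mathcal V)\phi_0=\lambda_0\rho\phi_0$. Then $v_k=w_k/\phi_0$ satisfies
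\begin{equation*}
-\nabla\cdot(\phi_0^2A_0\nabla v_k)=(\lambda_k-\lambda_0)\rho\phi_0^2v_k.
\end{equation*}
Testing with $v_k$ shows that $\lambda_k>\lambda_0$. Normalize $\phi_0$ so that $\rho\phi_0^2$ has mean $1$. By Moser's theorem \cite{Mo}, there is a smooth diffeomorphism $\Psi$ of $\R^d$ with $\Psi(x)-x$ periodic and $\det D\Psi=\rho\phi_0^2$. Put
\begin{equation*}
A=\big(\rho^{-1}D\Psi\,A_0\,(D\Psi)^T\big)\circ\Psi^{-1}.
\end{equation*}
Then $v_k\circ\Psi^{-1}$ is an eigenfunction of $-\nabla\cdot(A\nabla)$ with eigenvalue $\lambda_k-\lambda_0\asymp l_k^2$. After rescaling the period and multiplying $A$ by a constant, we have \eqref{ellip} and \eqref{perio}. The bound \eqref{decay} follows from \eqref{final}.
\end{proof}

\section{Lower bounds for doubling constants}

\begin{proof}[Proof of Theorem \ref{thm.doubling}]
Apply Theorem \ref{thm.main} in dimension $d-1$, and call the resulting matrix $A'$. Write $x=(x',x_d)$ and let $A(x)=\operatorname{diag}(A'(x'),1)$. The function
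\begin{equation*}
v(x)=\mathsf u_k(x')\cosh(\sqrt{E_k}\,x_d)
\end{equation*}
solves $\cL_1(v)=0$. Choose $z\in\Z^{d-1}\times\{0\}$ with $\big||z|-\theta/(2\e)\big|\le1$. Then $u_\e(x)=v(z+x/\e)$ solves $\cL_\e(u_\e)=0$.

For small $\e$, the ball $B(z,\theta/\e)$ contains $B_{\theta/(3\e)}$. The ball $B(z,\theta^3/\e)$ lies in $\{|x'|\ge\theta/(5\e)\}$. By \eqref{decay}, uniformly in $k$,
\begin{equation*}
\int_{B(z,1/\e)}v^2\le e^{3\sqrt{E_k}/\e},\qquad\int_{B(z,\theta/\e)}v^2\ge1,\qquad\int_{B(z,\theta^3/\e)}v^2\le\exp\big(-\sqrt{E_k}\,e^{c/\e}\big).
\end{equation*}
The first two bounds give \eqref{precond} with $b_k=3\sqrt{E_k}$. By the last two, the product of the doubling ratios at $r=\theta$ and $r=\theta^2$ is at least $\exp(\sqrt{E_k}\,e^{c/\e})$. After decreasing $c$, one of the two ratios is at least $N^{\exp(c/\e)}$.
\end{proof}

\end{document}
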